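\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{corollary*}{Corollary}
\newcommand\dG{\check G}
\newcommand\dT{\check T}
\newcommand\g{\check{\mathfrak g}}
\newcommand\fk{\mathfrak k}
\newcommand\fm{\mathfrak m}
\newcommand\FF{\mathbb F}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\newcommand\Ql{\overline{\QQ}_\ell}
\newcommand\cI{\mathcal I}
\newcommand\cP{\mathcal P}
\newcommand\tD{{}^3D_4}
\newcommand\tF{{}^2F_4}
\DeclareMathOperator\Kl{Kl}
\DeclareMathOperator\Sw{Swan}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\PGL{PGL}
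\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}

\begin{document}
\title{Monodromy of exceptional Kloosterman sheaves in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heinloth, Ng\^o and Yun attached a Kloosterman sheaf on $\Gm$ to a split group and a multiplicative character, and found its geometric monodromy group when the character is trivial. We determine this group in types $F_4$, $E_6$, $E_7$ and $E_8$, for every character and in every characteristic. The answer contains two groups of positive dimension which occur only in characteristics $2$ and $3$. It also contains a list of finite groups, among them $\tD(2).3$, $\tF(2)$ and $U_3(8).6$ in odd characteristic.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Review of Kloosterman sheaves and their monodromy}
Let $k$ be a finite field of characteristic $p$. Let $G$ be a split, almost simple, simply connected group over $k$, with maximal torus $T$ and dual group $\dG$ over $\Ql$. From an affine generic character $\phi$ and a character $\chi$ of $T(k)$, Heinloth, Ng\^o and Yun \cite[Theorem 1]{HNY} construct a pure $\dG$-local system $\Kl_{\dG}(\phi,\chi)$ on $\Gm$. Its geometric monodromy group $H\subset\dG$ controls the distribution of the associated exponential sums.

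For $\chi=1$ and $p>2$ ($p>3$ in type $B_3$), the group $H$ is computed in \cite[Theorem 3]{HNY}. Xu and Zhu \cite{XZ} removed the restriction on $p$. In types $F_4,E_6,E_7,E_8$ the answer is $F_4,F_4,E_7,E_8$. Both proofs start from the principal unipotent monodromy at $0$. For general $\chi$ this element is lost, and $H$ can be disconnected or finite.

In the classical types and in type $G_2$ the question is one about hypergeometric sheaves, studied by Katz and by Katz--Tiep \cite{ESDE,KT}. In particular Katz \cite{KG2} settled $G_2$ in every characteristic. For the other exceptional types the closest results known to us are the following. Gross \cite{Gr} used Deligne--Lusztig curves and known embeddings to build rigid local systems with groups $\PGL_2(q)$, $L_2(q)$ and $U_3(8)$ in their natural characteristic. Xu and Yi \cite{XY} found the monodromy of a related Airy sheaf when $p>2N+1$, where $N$ is the dimension of the smallest representation.

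\subsection{Motivation and goal of the paper}
The goal is to find $H$ in types $F_4,E_6,E_7,E_8$ with no hypothesis on $\chi$ or $p$. This is done in Theorems \ref{th:inf} and \ref{th:fin}. View $\chi$ as a homomorphism $k^\times\to\dT$, and let $s$ generate its image. Here is a sample of the answer, combined with Deligne's equidistribution theorem \cite{Weil2}.

\begin{corollary*}
Let $\dG=E_8$ and $p\ne3$. Then $H$ is finite if $s$ is regular of order $30$, of order $31$ with $p\in\{2,5,61\}$, of order $32$ with $p=31$, or of order $33$ with $p=2$. In all other cases $H=E_8$, and the Frobenius classes of $\Kl_{\dG}(\phi,\chi)$ obey the Sato--Tate law of the compact group $E_8$.
\end{corollary*}

\subsection{Method of proof}
The principal unipotent element is replaced by the fact that all breaks at $\infty$ are at most $1/h$, where $h$ is the Coxeter number. This leaves very few semisimple subgroups normalized by inertia; Kamgarpour and Sage \cite{KS} use a similar principle for connections. The same list determines the local monodromy at $\infty$, even for bad $p$. The $p$-adic argument of Xu and Yi \cite{XY} then shows that $H$ can be read off from any local system with the right ramification.

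It remains to list the candidates and to construct such local systems. Most of the new finite groups come from reducing Kloosterman sheaves modulo $2$ and embedding the resulting group in a complex Lie group. Theorem \ref{th:fin} depends on the classification of finite simple groups, through \cite{LS99}.

\subsection{Open problems}
We do not treat the twisted quasi-split forms of \cite[\S7.2]{HNY}, and we add nothing in the classical types. When $H$ is not its own normalizer, the arithmetic monodromy group remains to be computed.

\subsection{Organization of the paper}
The results are stated in \S\ref{s:state}. In \S\ref{s:coh} and \S\ref{s:loc} we study the ramification. Theorem \ref{th:inf} is proved in \S\ref{s:inf}, and Theorem \ref{th:fin} in \S\ref{s:fin} and \S\ref{s:cov}. Two calculations are left to the appendices \S\ref{a:D4} and \S\ref{a:24}.

\section{Subgroups of the dual group---Statement of main results}\label{s:state}

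From now on $\dG$ is adjoint of type $F_4,E_6,E_7$ or $E_8$. Its rank is $r$, and its Coxeter number is $h=12,12,18,30$. Notation for finite groups, and facts about their classes, characters and local subgroups, are taken from \cite{Atlas}.

\subsection{Groups of positive dimension}\label{ss:M}
Consider the subsystem subgroups
\[
M=D_4\subset F_4,\qquad M=E_6,\ A_2^3,\ A_1^7\subset E_7,\qquad M=A_2^4\subset E_8,
\]
and put $d=3,2,6,7,8$ respectively. The centralizer $A$ of $M$ is diagonalizable, and $N(M)/MA$ is $S_3$, $\ZZ/2$, $S_3\times\ZZ/2$, $\GL_3(2)$, $\GL_2(3)$. In the last two cases this group is $\Aut Z(M)$. It always has a single class of cyclic subgroups of order $d$.

If $x\in N(M)$ lifts a generator of such a subgroup, then $1-x$ is surjective on $A$ and bijective on $Z(M)$. So $M.d:=M\langle x\rangle$ is well defined up to conjugacy. It has $d$ components. In $E_6$ we use the subgroups $F_4$ (with $d=1$) and $D_4.3\subset F_4$, to which the same remarks apply.

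Let $\Sigma(M)$ be the set of semisimple elements conjugate into a component which generates $\pi_0(M.d)$. Two of these sets have a simple description. In $\PGL_2\times G_2\subset F_4$, resp.\ $\PGL_2\times F_4\subset E_7$, let $\sigma\in\PGL_2$ have order $3$, resp.\ $2$. Then $\Sigma(D_4)$, resp.\ $\Sigma(E_6)$, consists of the conjugates of $\sigma u$, with $u$ semisimple in the second factor.

\begin{table}[ht]
\caption{Proper monodromy groups of positive dimension}\label{t:M}
\begin{tabular}{l|c|c|c|c|c|c}
$\dG$ & $E_6$ & $F_4,E_6$ & $E_7$ & $E_7$ & $E_7$ & $E_8$\\\hline
$M.d$ & $F_4$ & $D_4.3$ & $E_6.2$ & $A_2^3.6$ & $A_1^7.7$ & $A_2^4.8$\\
$p$ & any & $\ne3$ & $\ne2$ & $\ge5$ & $2$ & $3$
\end{tabular}
\end{table}

For given $\dG$ and $p$, the groups in Table \ref{t:M} form a chain.

\begin{theorem}\label{th:inf}
Let $p,\phi,\chi$ be arbitrary, and suppose that $H$ is infinite. Then $H$ is conjugate to the smallest group $M.d$ listed for $(\dG,p)$ in Table \ref{t:M} such that $s\in\Sigma(M)$. If there is no such group, then $H=\dG$.
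\end{theorem}

\subsection{Finite groups}
Let $I\subset H$ be the image of inertia at $\infty$. We shall see that $I=P\rtimes\langle c\rangle$ is given by Table \ref{t:I}, where $P$ is the image of wild inertia. Each entry of the last column is a single conjugacy class.

\begin{table}[ht]
\caption{Local monodromy at $\infty$}\label{t:I}
\begin{tabular}{l|l|l|l}
$\dG$ & $p$ & $I$ & class of $c$\\\hline
any & $p\nmid h$ & $\FF_p(\zeta_h){:}h$ & regular of order $h$\\
$F_4,E_6$ & $2$ & $2^{2+3+6}{:}21$ & $\sigma u$, with $u$ regular of order $7$ in $G_2$\\
$F_4,E_6$ & $3$ & $3^3{:}13$ & regular of order $13$\\
$E_7$ & $2$ & $2^{3+6}{:}21$ & order $21$, in $\Sigma(A_1^7)$\\
$E_7$ & $3$ & $3^{1+3+3}{:}26$ & $\sigma u$, with $u$ regular of order $13$ in $F_4$\\
$E_8$ & $2,\ 5$ & $2^5{:}31,\ 5^3{:}31$ & regular of order $31$\\
$E_8$ & $3$ & $3^{2+8}{:}32$ & order $32$, in $\Sigma(A_2^4)$
\end{tabular}
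\end{table}

Let $\Gamma$ be a finite group. We say that $s$ has \emph{$\Gamma$-type $m$} if it is the image, under some embedding $\Gamma\hookrightarrow\dG$, of an element of order $m$ which generates $\Gamma/[\Gamma,\Gamma]$. For $\Gamma=\tD(2).3$ or $2^2.\Omega_8^+(2).3$ and $m=24$, the $3$-part of such an element has centralizer $3\times G_2(2)$. We write $24^+$ if the $2$-part lies in $G_2(2)'$, and $24^-$ if it does not.

\begin{table}[ht]
\caption{Finite monodromy groups other than $I$}\label{t:F}
\begin{tabular}{l|r|l|l}
$\dG$ & $p$ & $\Gamma$ & condition on $s$\\\hline
$F_4,E_6$ & $2$ & $\tD(2)$ & regular of order $13$\\
 & $3$ & $L_2(27)$ & regular of order $14$\\
 & $5$ & $L_2(25)$ & regular of order $13$\\
 & $5$ & $2^2.\Omega_8^+(2).3$ & $\Gamma$-type $18$, $21$ or $24^-$\\
 & $7$ & $\tD(2).3$ & $\Gamma$-type $18$ or $24^+$\\
 & $13$ & $\PGL_2(13)$ & regular of order $14$\\
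 & $13$ & $\tD(2).3$ & $\Gamma$-type $18$, $21$ or $24^-$\\\hline
$E_6$ only & $5$ & $\tF(2)'$ & $\Gamma$-type $16$\\
 & $13$ & $\tF(2)$ & $\Gamma$-type $16$ or $20$\\\hline
$E_7$ & $2$ & $U_3(8)$ & regular of order $19$\\
 & $2$ & $2^3.L_2(4)^7.7$ & order $35$, in $\Sigma(A_1^7)$\\
 & $7$ & $L_2(7)^3.6$ & order $24$, in $\Sigma(A_2^3)$\\
 & $19$ & $\PGL_2(19)$ & regular of order $20$\\
 & $19$ & $U_3(8).6$ & $\Gamma$-type $24$\\
 & $37$ & $L_2(37)$ & regular of order $19$\\\hline
$E_8$ & $2$ & $L_2(32)$ & regular of order $33$\\
 & $3$ & $3^2.L_2(9)^4.8$ & order $40$, in $\Sigma(A_2^4)$\\
 & $31$ & $\PGL_2(31)$ & regular of order $32$\\
 & $61$ & $L_2(61)$ & regular of order $31$
\end{tabular}
\end{table}

\begin{theorem}\label{th:fin}
Let $p,\phi,\chi$ be arbitrary. Then $H$ is finite if and only if one of the following holds.
\begin{enumerate}
\item The element $s$ is conjugate to $c$. In this case $H=I$.
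\item The triple $(\dG,p,s)$ appears in Table \ref{t:F}. In this case $H\cong\Gamma$.
\end{enumerate}
\end{theorem}

As $k$ and $\chi$ vary, $s$ runs through all classes of finite order prime to $p$. So every entry of the three tables occurs.

\section{Cohomological properties of Kloosterman sheaves}\label{s:coh}

\subsection{Admissible local systems}
Let $t$ be the coordinate of $\Gm$, and put $\pi=\pi_1(\mathbb G_{m,\bar k})$. A \emph{translation} is a map $t\mapsto at$. Let $\cI_0,\cI_\infty$ be the inertia groups and $\cP\subset\cI_\infty$ the wild inertia group. Fix a topological generator $\tilde c$ of a complement to $\cP$.

Let $\rho$ be a homomorphism from $\pi$ which is tame at $0$. We write $H$ for the Zariski closure of its image, and $I,P,c$ for the images of $\cI_\infty,\cP,\tilde c$. The order of $c$ is $e$. The image of a fixed generator of tame inertia at $0$ is $\gamma$, and its semisimple part is $s$. The quotient of $H$ by the normal closure of $P$ is topologically generated by $c$, and also by $\gamma$.

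\begin{definition}
An \emph{admissible parameter} is a homomorphism $\cI_\infty\to\dG$ with finite image which is wild and has all breaks at most $1/h$. A local system $\rho:\pi\to\dG(\Ql)$ is \emph{admissible} if it descends to a finite field, $H$ is reductive, $\rho$ is tame at $0$, and $\rho$ is wild at $\infty$ with all breaks at most $1/h$.
\end{definition}

We use four standard facts about finite quotients $I$ of $\cI_\infty$.
\begin{itemize}
\item[(R1)] Swan conductors are integers, for coefficients of any characteristic other than $p$ \cite[Ch.~1]{GKM}. So if the breaks are at most $1/h$, then $P$ acts trivially on every such representation of $I$ of dimension less than $h$. In particular, a character of $P$ fixed by $c^d$ with $0<d<h$ is trivial.
\item[(R2)] If $P$ is abelian, the breaks lie in $\frac1e\ZZ$ (Hasse--Arf). The characters of break $1/e$ are the Artin--Schreier characters of the functions $bt^{1/e}$, $b\in\bar k^\times$. Translations act transitively on $b$.
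\item[(R3)] The last ramification group, with break $\nu>0$, is elementary abelian and central in $P$. The eigenvalues of $c$ on it are the $\FF_p$-conjugates of one root of unity which depends only on $\nu$. Its order is the prime-to-$p$ part of the denominator of $\nu$. This is the equivariance of the refined Swan conductor \cite[\S1]{Sa}.
\item[(R4)] The map $\cI_\infty\to I$ extends to $\pi\to I$, tame at $0$, with $\gamma$ generating a complement to $P$. Conversely, if $H$ is finite and $P$ lies in a normal $p$-subgroup of $H$, then $H=I$ (Katz--Gabber \cite{LG}).
\end{itemize}

\begin{lemma}\label{l:swan}
If $\rho$ is admissible, then $\gamma$ is regular, $\g^I=0$, the group $I$ is finite, and $\Sw(W)=\dim W^\gamma$ for every $H$-submodule $W\subset\g$.

For an admissible parameter, $c$ is regular, $\g^P$ is toral, and $\Sw(W)=\dim W^c$ for every $I$-submodule $W\subset\g$. Every closed subgroup containing $I$ is reductive.
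\end{lemma}
\begin{proof}
If $W$ is semisimple, tame at $0$ and without invariants, the Grothendieck--Ogg--Shafarevich formula gives
\begin{equation}\label{GOS}
\dim W^\gamma+\dim W^I\le\Sw(W).
\end{equation}
Let $L$ be a minimal Levi subgroup containing $H$. By (R1) it is not a torus. A simple factor of $L$, of rank $r_1$ and Coxeter number $h_1$, has no $H$-invariants in its Lie algebra. So \eqref{GOS} gives $r_1\le r_1(h_1+1)/h$. For proper Levi subgroups $h_1\le6,8,12,18$ in the four types, hence $L=\dG$.

Now $r\le\dim\g^\gamma+\dim\g^I\le\Sw(\g)\le r+r/h<r+1$. Thus $\gamma$ is regular, $\g^I=0$, and \eqref{GOS} is an equality for all summands of $\g$. A power of $c$ lies in the centralizer of $I$, which is finite, so $I$ is finite.

For a parameter, apply this to the extension in (R4). The algebra $\g^P$ is toral because an automorphism of a nonzero semisimple Lie algebra has fixed vectors. Finally $I$ lies in no proper parabolic subgroup, which gives the last claim.
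\end{proof}

\subsection{The ramification of Kloosterman sheaves}
For nonzero $y\in\ZZ_{(p)}/\ZZ$, let $B_p(y)$ be the mean of the periodic sequence $\{p^jy\}-\frac12$.

\begin{proposition}\label{p:Kl}
The local system $\Kl_{\dG}(\phi,\chi)$ is admissible, and the semisimple part $s$ of $\gamma$ generates a conjugate of $\chi(k^\times)$. Suppose that $H$ is finite, and write $s=\exp(2\pi ix)$ with $x\in X_*(\dT)_\QQ$. Then, summing over the positive roots of $\dG$,
\begin{equation}\label{stick}
\sum_{\alpha>0}B_p(\alpha(x))\,\alpha^\vee=0 .
\end{equation}
\end{proposition}
\begin{proof}
Purity implies that $H$ is reductive.

\noindent{\bf Step I. The point $0$.} Let $f_\chi$ be the cuspidal eigenfunction of \cite[\S2]{HNY}. It is supported on the big cell, and its equivariance at $0$ and $\infty$ determines it up to a scalar. Let $a$ be a simple affine root at $0$. Its coroot $\alpha$ is a root of $\dG$. The pro-$p$ Iwahori--Hecke operator of the reflection $n_a$ sends $f_\chi$ to a multiple of $f_{s_\alpha\chi}$.

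To find the multiple, evaluate at the trivial bundle. We have $u_a(y)n_a=u_{-a}(y^{-1})\alpha(-y)u_a(-y^{-1})$ for $y\ne0$, and $-a$ is simple at $\infty$. So the multiple is a Gauss sum
\[
g(\chi\circ\alpha)=\sum_{y\in k^\times}\psi(b/y)\chi(\alpha(-y)),\qquad b\ne0 .
\]
Multiply along a reduced word for a dominant coweight $\mu$ of $G$. We find that $f_\chi$ is an eigenvector of the operator of $\mu(t)$, with nonzero eigenvalue. Hence the component at $0$ of its automorphic representation embeds in the normalized principal series of a tame character $\tilde\chi$ extending $\chi$. Up to roots of unity and an overall inversion,
\begin{equation}\label{gauss}
\tilde\chi(\mu(t))=\prod_{\alpha>0}\bigl(g(\chi\circ\alpha)/\sqrt{|k|}\bigr)^{\langle\mu,\alpha^\vee\rangle}.
\end{equation}

By \cite{La} the automorphic representation has a global parameter. By local-global compatibility and compatibility with parabolic induction \cite{GL}, its semisimplified restriction to the Weil group at $0$ is the parameter of $\tilde\chi$. By Chebotarev's theorem it agrees with $\Kl_{\dG}(\phi,\chi)$ in every representation, up to semisimplification. This gives tameness and the class of $s$.

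\noindent{\bf Step II. The point $\infty$.} For $\chi=1$ the sheaf is wild \cite[\S5]{HNY}. Up to translation, its $p$-adic companion is the Frenkel--Gross connection $\mathrm{Be}$, whose $p$-adic slopes at $\infty$ are at most $1/h$ \cite[Theorem 1.2.4 and \S4.5]{XZ}. Companions on a curve have the same local monodromy in each representation (\cite[9.8]{De}, \cite{Ab}; see also \cite{XY}). So the breaks are at most $1/h$.

The Hecke eigenvalues of $f_\chi$ are sums of products of values of $\psi$ and $\chi$, with coefficients in $\ZZ[1/p]$ independent of $\chi$ and $\ell$. Hence the breaks do not depend on $\ell$. Removing the $\ell$-primary part of $\chi$ does not change the semisimplified reduction modulo $\ell$, so it does not change the breaks. Doing this for each prime dividing the order of $\chi$ reduces us to $\chi=1$.

\noindent{\bf Step III.} If $H$ is finite, then $s$ is regular and the normalizer of $H$ is finite, by Lemma \ref{l:swan}. So the arithmetic monodromy is finite and \eqref{gauss} is a root of unity. Stickelberger's theorem, at any prime above $p$, gives \eqref{stick}.
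\end{proof}

\section{Local monodromy and rigidity}\label{s:loc}

\subsection{Subgroups normalized by inertia}

\begin{lemma}\label{l:M}
Let $I$ be the image of an admissible parameter, and let $M\ne1,\dG$ be a connected semisimple subgroup normalized by $I$. Then $M$ is conjugate to one of the groups of \S\ref{ss:M}. Moreover $P\subset M$ and $M\langle c\rangle=M.d$. In particular $d\mid e$.
\end{lemma}
\begin{proof}
By (R1), $P$ acts trivially on the Dynkin diagram of $M$. Let $\fk^n$ be a $c$-orbit of simple ideals of $\fm$, so that $p\nmid n$. Let $r'$ be the number of orbits of $c^n$ on the diagram of $\fk$. Since $c$ is regular, $\Sw(\fk^n)=\dim(\fk^n)^c=r'$. Therefore
\begin{equation}\label{ratio}
n\dim\fk/r'\ge h .
\end{equation}
Equality forces $\fk^P=0$. This requires $p=2$ if $\fk=A_1$, and $p=3$ if $\fk=A_2$.

We record the order of the diagram automorphism by a left superscript. The largest values of $\dim\fk/r'$ in ranks $1,2,3,4$ are $3,8,\frac{15}2,14$. In rank at most $8$, the values at least $18$ are $\frac{39}2,19,20,31$, for ${}^2E_6,E_7,{}^2A_8,E_8$.

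In $E_8$ this leaves only $({}^2A_2)^4$. In $E_7$ it leaves ${}^2E_6$, $({}^2A_2)^3$, $A_1^7$, $G_2^3$ and $A_1^6$. The first three are unique up to conjugacy, and $G_2^3$ does not exist \cite{Dy}. For $A_1^6$ equality holds in \eqref{ratio}, which contradicts $p\nmid n$.

Let $h=12$. The normalizer of $M$ lies in a maximal closed subgroup, which is reductive and to which \eqref{ratio} applies. By \cite{LS04}, its identity component is one of
\begin{align*}
&B_4,\ D_4,\ A_1C_3,\ A_2A_2,\ A_1G_2,\ A_1&&\text{in }F_4,\\
&A_1A_5,\ A_2^3,\ D_4T_2,\ F_4,\ C_4,\ A_2G_2,\ G_2,\ A_2&&\text{in }E_6 .
\end{align*}
Only $F_4$, $\tD$ and $A_2^3$ satisfy \eqref{ratio}. The normalizer of $A_2^3$ is $A_2^3.S_3$, so for this group $n=3$ and equality holds, which is impossible. Inside $D_4$, the only proper subalgebra satisfying \eqref{ratio} is $A_1^4$, again with equality.

In all cases there is no room for a second orbit of ideals. Finally $P\subset MA$, and $c^d$ acts trivially on the abelian group $MA/M$. So $P\subset M$ by (R1).
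\end{proof}

Let $M$ be as in the lemma, or $M=\dG$ and $d=1$. Write $M/Z(M)=K^n$ with $K$ simple. Let $\rho$ be a parameter or a local system with values in $M.d$. Restrict it to the Kummer cover of degree $n$ and project to one factor. This gives $\rho'$ with values in $\Aut(K)$, and we denote its invariants by $H',I',P',c',e',\gamma'$. By Shapiro's lemma, once the map to $\pi_0(M.d)$ is fixed, giving $\rho'$ is the same as giving $\rho$ modulo $Z(M)$.

\subsection{The monodromy at $\infty$}
For $p\nmid\#W$ the next result is due to Gross and Reeder \cite{GR}, who also give examples at bad primes.

\begin{proposition}\label{p:loc}
There is a unique admissible parameter up to conjugation and translation. It is described by Table \ref{t:I}.
\end{proposition}
\begin{proof}
Existence follows from Proposition \ref{p:Kl}.

\noindent{\bf Step I.} Suppose that $\g^P$ is the Lie algebra of a maximal torus $\dT$, so that $P\subset\dT$. The root spaces have total dimension $rh$ and Swan conductor $r$, so their breaks all equal $1/h$. By (R2), $p\nmid h$. By (R3), the image of $c$ in the Weyl group has an eigenvalue of order $h$. It is therefore a Coxeter element \cite{Sp}.

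All lifts of Coxeter elements are conjugate under $N(\dT)$ and have order $h$. Thus $1/h$ is the only positive break, and $P$ is the $\FF_p(\zeta_h)$-line in $\dT[p]$ prescribed by (R3). Uniqueness follows from (R2).

\noindent{\bf Step II.} In the remaining case, take $M$ minimal among the nontrivial connected semisimple subgroups normalized by $I$. Let $J$ be the last ramification group of $I'$. By minimality $\fk^J$ is toral, and if it were nonzero its centralizer would be a Cartan subalgebra. By (R1), $P$ would then centralize a Cartan subalgebra of $\fm$. For each possible $M$ this subalgebra contains regular elements of $\g$, and we would be in Step I.

So $\fk^J=0$, and $\fk$ has the single break $\nu=r'/\dim\fk$. Since $J$ lies in no torus, $p$ is a torsion prime of $K$. Also $p\nmid d$, and $J$ has rank at most $9$ \cite{Gri}. Now (R3) excludes $(K,p)=(F_4,2),(E_6,2),(E_7,2),(E_7,3),(E_8,3)$. This leaves the following cases.
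\[
\begin{array}{c|cccccccc}
K&A_1&{}^2A_2&\tD&{}^2E_6&F_4&E_6&E_8&E_8\\\hline
\nu&1/3&1/8&1/14&2/39&1/13&1/13&1/31&1/31\\
J&2^2&3^2&2^3&3^3&3^3&3^3&2^5&5^3\\
Z_K(J)&J&J&2^{3+6}&3^{3+3}&J&3^{3+3}&2^{5+10}&J\\
e'&3&8&21&26&13&13&31&31
\end{array}
\]
Here we use the classification of non-toral elementary abelian subgroups \cite{Al,Gri}, \cite[\S8]{AGMV}. In each column, a subgroup with finite centralizer and with an automorphism as in (R3) is the Jordan subgroup. It is unique up to conjugacy, and $N_K(J)$ induces $\SL(J)$ on it. For $\tD$, rank $6$ is impossible because triality permutes the three classes of subgroups $2^6$.

As $Z_K(J)$ is a $p$-group, $e'$ is the order of $c'$ in $\GL(J)\times\Out(K)$. By (R3) the characteristic polynomial of $c'$ on $J$ is prescribed, and it is irreducible. This determines $c'|_J$ up to $\SL(J)$. By the Schur--Zassenhaus theorem, the pair $(J,c')$ with a given outer class is unique up to $K$-conjugacy.

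If $\nu=1/e'$, then $P'=J$, and $\rho'$ is unique up to translation by (R2). For $\tD$ and ${}^2E_6$ we have $1/e'<\nu<2/e'$. By (R2), $P'$ is then nonabelian, and the abelian group $P'/J$ has the single break $1/e'$. So $P'/J$ is a nonzero vector space over $\FF_p(\zeta_{e'})$, and counting gives $P'=Z_K(J)$. After a translation, two such parameters agree modulo $J$. They then differ by an equivariant homomorphism $\cP\to J$. This is trivial by (R2), because $c'$ has order $7$, resp.\ $13$, on $J$, and this order is less than $1/\nu$.

Thus $\rho'$ is unique in all cases. This argument used only that $\fk$ has the single break $\nu$. For later use we record:
\begin{equation}\label{cent}
\text{if }d>1,\text{ then }P'=Z_K(J),\quad Z_K(P')=J,\quad\text{and $J$ is irreducible under $c'$.}
\end{equation}
Moreover $P'/J$ is then trivial or irreducible.

\noindent{\bf Step III.} In Step II we always have $p\mid h$, and $(\dG,p)$ determines the type of $M$. The only exception is $(E_6,3)$. There the Jordan subgroup of $F_4$ has no fixed vector in $\mathfrak e_6$, so we may run the argument with $M=E_6$.

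Let $d>1$. The break of $\fm$ is $\frac1{14},\frac2{39},\frac1{21},\frac1{32}$ for $M=D_4,E_6,A_1^7,A_2^4$. Since $\Sw(\g)=r$, the mean break of $\g/\mathrm{Lie}(MA)$ is $\frac1{12},\frac1{18},\frac3{56},\frac7{216}$, which is larger. So the last ramification group of $I$ is $Z(M)$, with this break. This gives the groups in Table \ref{t:I}. It also fixes the class of $c$ in $N(M)/MA$: use (R3) for $A_1^7$ and $A_2^4$, while in the other two cases there is only one class of order $d$.

Hence two admissible parameters agree modulo $Z(M)$, after conjugation and translation. On $\cP$ they differ by an equivariant homomorphism to $Z(M)$, which is trivial by (R1). Since $1-c$ is bijective on $Z(M)$, they are conjugate.

Finally, for $\tD$ and ${}^2E_6$ the elements $c'^7$ and $c'^{13}$ centralize $J$. Their fixed groups are thus $G_2$ and $F_4$, and not $A_2$ and $C_4$. Together with the regularity of $c$, this gives the last column of Table \ref{t:I}.
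\end{proof}

The conditions on $p$ in Table \ref{t:M} say exactly that $d\mid e$.

\subsection{Rigidity}
The following tool is proved by the method of Xu and Yi \cite{XY}, who treat $s=1$ and $p\nmid\#W$.

\begin{proposition}\label{p:rig}
Two admissible local systems with conjugate $s$ are conjugate up to translation. In particular $H=H(s)$ depends only on the class of $s$. If $H(s)$ is finite, then $H(s')\cong H(s)$ for every generator $s'$ of $\langle s\rangle$.
\end{proposition}
\begin{proof}
Descend both systems to a finite field. The identity component of the arithmetic monodromy group is $H^\circ$, because $\g^H=0$, and it is semisimple \cite[1.3.9]{Weil2}. By Drinfeld's theorem \cite{Dr}, which rests on \cite{Ab}, the $\ell$-adic and $p$-adic pro-semisimple completions of the fundamental group are canonically isomorphic. So the two systems correspond to $\dG$-valued overconvergent $F$-isocrystals $\mathcal E_1,\mathcal E_2$, and it suffices to compare these.

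By the $p$-adic local monodromy theorem \cite[7.1.1]{An}, the restriction of $\mathcal E_i$ to the Robba ring at $0$ or $\infty$ is given by a representation of inertia and a commuting nilpotent element. In every representation of $\dG$ these agree with the $\ell$-adic ones. At $\infty$ we get an admissible parameter, and the nilpotent element vanishes. By Proposition \ref{p:loc} we may translate so that both $\mathcal E_i$ are isomorphic to $\mathrm{Be}$ on an annulus at $\infty$. On an annulus at $0$, both are isomorphic to one connection $d+(\lambda+N)dt/t$, with $\lambda$ rational and with regular monodromy.

Glue $\mathcal E_i$ to these two connections on the residue discs. By GAGA we obtain algebraic connections $\nabla_i$ on $\Gm$ over $\overline\QQ_p\cong\mathbb C$. They have the same formal type of slope $1/h$ at $\infty$, and regular singularities at $0$ with the same regular monodromy. Lift them to the simply connected group, with conjugate monodromies at $0$. The formal types at $\infty$ still agree, because all lifts of a Coxeter element are conjugate under the torus.

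For simply connected groups, Hohl and Jakob \cite[Theorem 1.1.1]{HJ} prove that such a connection is determined by these local data. So $\nabla_1\cong\nabla_2$, and $\mathcal E_1\cong\mathcal E_2$ as isocrystals. Their automorphism group is finite, so the Frobenius structures agree over a finite extension. This proves the first claim. For the last, apply an automorphism of $\overline\QQ$ to $H\subset\dG(\overline\QQ)$.
\end{proof}

\section{Global monodromy: proof of Theorem \ref{th:inf}}\label{s:inf}

Suppose that $H$ normalizes a group $M$ as in Lemma \ref{l:M}. Then $P\subset M$, so $HM/M$ is generated by $c$, and also by $\gamma$. Hence $H\subset M.d$ and $s\in\Sigma(M)$. If $H$ is infinite and $H\ne\dG$, this applies to the semisimple group $M=H^\circ$, and gives $H=M.d$. Theorem \ref{th:inf} therefore follows from the converse.

\begin{proposition}\label{p:locus}
If $M.d$ is listed for $(\dG,p)$ in Table \ref{t:M} and $s\in\Sigma(M)$, then $H(s)$ is conjugate into $M.d$.
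\end{proposition}
\begin{proof}
\noindent{\bf Case I: $F_4\subset E_6$.} Push out a Kloosterman sheaf for $F_4$, and apply Proposition \ref{p:rig}.

\noindent{\bf Case II: $D_4\subset F_4$ and $E_6\subset E_7$.} In the second case $p\ne2$, and we lift $\rho$ to the simply connected group, which does not change the breaks. Let $V$ be the representation of dimension $26$, resp.\ $56$. Under $A_1G_2$, resp.\ $A_1F_4$, it is
\[
(3,7)\oplus(5,1),\qquad\text{resp.}\qquad(2,26)\oplus(4,1).
\]
Let $\omega$ be a root of unity of order $3$, resp.\ $4$. Every $\sigma u$ has the eigenvalue $\omega$ on $V$ at least $3$, resp.\ $4$, times. A generic $\sigma u$ is regular. By semicontinuity on the Steinberg section \cite{St}, the same bound holds for $\dim\ker(\gamma-\omega)$, since $\gamma$ is regular.

On the other hand $\Sw(V)\le26/12$, resp.\ $56/18$. So \eqref{GOS} fails for a Kummer twist of $V$, and $H$ stabilizes a line in $V$. The stabilizer of that line is reductive, of dimension at least $27$, resp.\ $78$. By Lemma \ref{l:M} its semisimple part is $M$.

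\noindent{\bf Case III: $M=A_1^7,A_2^3,A_2^4$.} We construct an admissible system in $M.d$ with the given $s$. All generating components of $M.d$ meet the same semisimple classes, since they are permuted transitively by $N(M.d)$ and inversion, and $-1\in W$.

For $K=A_1$, let $\rho'$ be the projectivization of the classical Kloosterman sheaf with characters $(\eta,\eta^{-1})$ \cite{GKM}. For $K={}^2A_2$, take the sheaf $\mathcal K$ with characters $(\eta,1,\eta^{-1})$. It is irreducible and $\mathcal K^\vee\cong[-1]^*\mathcal K$. So its projectivization descends along $t\mapsto t^2$ to a system $\rho'$ with values in $\Aut(\PGL_3)$. An outer semisimple class is determined by its square, which has the form $\mathrm{diag}(z,1,z^{-1})$. In both cases we can therefore choose $\eta$ so that the induced system $\bar\rho:\pi\to M.d/Z(M)$ has the required class at $0$.

As $\pi$ has cohomological dimension $1$, the system $\bar\rho$ lifts to $M.d$. Every lift descends to a finite field. Every lift which is tame at $0$ has the required $s$, since $1-c$ is bijective on $Z(M)$. For $A_2^3$ the order of $Z(M)$ is prime to $p$. So every lift is tame at $0$ and has breaks at most $1/18$ at $\infty$.

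In the other two cases $p$ is the rank of the classical sheaf, so wild inertia acts irreducibly on it. Then $\fk$ is totally wild, with Swan conductor $1$. By Step II of Proposition \ref{p:loc}, $\bar\rho|_{\cI_\infty}$ lifts to an admissible parameter. Also $\bar\rho|_{\cI_0}$ has a tame lift. By Artin--Schreier theory on the Kummer cover of degree $d$, the map
\[
H^1(\pi,Z(M))\to H^1(\cI_0,Z(M))\times H^1(\cI_\infty,Z(M))
\]
is surjective. So some global lift restricts to these two local lifts, and it is admissible.
\end{proof}

\section{Global monodromy: the finite groups}\label{s:fin}

Theorem \ref{th:fin}(1) is now immediate. If $H=I$, then $\gamma$ is conjugate to a generator of $\langle c\rangle$, hence to $c$. The converse follows from (R4) and Proposition \ref{p:rig}.

\subsection{Covers of genus zero}
The next lemma uses the covers of \cite{Gr} in the opposite direction.

\begin{lemma}\label{l:zero}
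Let $\rho$ be admissible with values in $M.d$, where possibly $M=\dG$. Suppose that $P'$ is abelian of order $q$.
\begin{enumerate}
\item If $\gamma'^{e'}=1$, then $H'=I'$.
\item If $e'=q-1$ and $\gamma'$ has order $q+1$, then $H'\cong\PGL_2(q)$. If $e'=(q-1)/2$ and $\gamma'$ has order $(q+1)/2$, then $H'\cong L_2(q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma$ be $\FF_q\rtimes\mu_{e'}$, $\PGL_2(q)$ or $L_2(q)$. The cover $\PP^1\to\PP^1/\Gamma$ has two branch points. One is tame, of index $e'$, $q+1$ or $(q+1)/2$. At the other, the local extension is $y^q-y=t^{1/e'}$, up to translation. By \S\ref{s:loc}, this is also the extension cut out by $\rho'$. The pull-back of $\rho'$ is thus unramified on $\PP^1$, hence trivial. So $H'$ is a quotient of $\Gamma$ in which $I'$ survives, and $H'=\Gamma$.
\end{proof}

This proves that the conditions in Table \ref{t:F} are sufficient in all rows involving $\PGL_2$ or $L_2$. When $s$ is required to be regular, take $M=\dG$.

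In the other three rows use Proposition \ref{p:locus}. There $(n,q)=(7,4),(3,7),(4,9)$. The semisimple part of $\gamma'$ has order $q+1$, so it is regular in $K$ and equals $\gamma'$. The $n$ projections of $P$ correspond to the distinct Artin--Schreier spaces $\zeta_e^j\FF_q\,t^{1/e}$, $0\le j<n$. By Goursat's lemma, the normal closure of $P$ maps onto $L_2(q)^n$. It contains $Z(M)$ if $p=2,3$, and it is $L_2(7)^3$ if $p=7$. Adjoining $c$ gives the stated groups.

\subsection{The list is complete}

\begin{proposition}\label{p:nec}
If $\rho$ is admissible, $H$ is finite and $H\ne I$, then $(\dG,p,H,s)$ appears in Table \ref{t:F}.
\end{proposition}

We use two results on a finite subgroup of an adjoint exceptional group. First, suppose that it lies in no proper closed subgroup of positive dimension. Then it is almost simple, or normalizes a Jordan subgroup, or lies in a subgroup of $E_8$ of order $86400$ \cite{Al,Bo,CG}.

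Second, the nonabelian simple subgroups are known \cite{LS99}. In $F_4$ and $E_6$ they are among
\[
\mathrm{Alt}_{5,6,7},\quad L_2(q)\ (q=7,8,11,13,17,19,25,27),\quad L_3(3),\ U_3(3),\ U_4(2),\ M_{11},\ \tD(2),\ \tF(2)',
\]
and the last does not lie in $F_4$. For $E_7$, which contains $\mathrm{PSO}_8$, add
\[
\mathrm{Alt}_{8,9},\ L_2(29),\ L_2(37),\ L_3(4),\ U_3(8),\ \mathrm{Sp}_6(2),\ \Omega_8^+(2),\ M_{12},\ J_2 .
\]
For $E_8$ add $\mathrm{Alt}_{10}$, $L_2(q)$ $(q=16,31,32,41,49,61)$, $L_3(5)$, $G_2(3)$ and $\mathrm{Sz}(8)$.

\begin{proof}[Proof of Proposition \ref{p:nec}]
Take $M$ minimal among the nontrivial connected semisimple subgroups normalized by $H$. By (R4), $P'$ lies in no normal $p$-subgroup of $H'$.

Suppose that $H'$ normalizes a nontrivial torus of $K$. By minimality it normalizes a maximal torus, which contains $P'$ by (R1). This is impossible. So $H'$ normalizes no nontrivial proper connected reductive subgroup of $K$. In particular its nontrivial normal subgroups have finite centralizer.

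\noindent{\bf Step I. $H'$ normalizes no elementary abelian subgroup $E\subset K$ with finite centralizer.}
If $|E|$ is prime to $p$, then $P'$ centralizes $E$ by (R1). Indeed the rank of $E$ is at most $9$, and at most $2$ when $n>1$, so it is less than $h/n$. Now $Z_K(P')^\circ$ is a torus, and $\pi_0Z_K(P')$ is a $p$-group \cite[Proposition A.4]{JMO}. So $E$ is toral, a contradiction.

Hence $E$ is a non-toral $p$-group, and $p\mid h$. Let $d>1$. Since $E^{P'}\ne1$, \eqref{cent} gives $J\subset E\subset P'$, so $E=J$. Then $P'=Z_K(J)$ is normal in $H'$, a contradiction.

For $d=1$ we need only treat Jordan subgroups $E$, by the first result quoted above. The element $c$ has order $13$ or $31$ and acts irreducibly on $E$. Hence $P$ centralizes $E$, and lies in the normal $p$-subgroup $H'\cap Z_K(E)$. This is again a contradiction.

\noindent{\bf Step II. $H'$ is almost simple.}
For $d=1$ this follows from Step I, since $|I|\nmid86400$ in type $E_8$. For $d>1$, Step I shows that the socle is a product $S_1\times\dots\times S_b\subset K$ of nonabelian simple groups. Each has $2$-rank at least $2$. So $b=1$ for $A_1$ and ${}^2A_2$, and $b\le3$ for $\tD$ and ${}^2E_6$. Assume $b>1$. By (R1), $P'$ normalizes each $S_i$.

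Suppose $p\mid h$. Then $P'$ centralizes a nontrivial $p$-element of $S_1$, so $S_1\cap J\ne1$ by \eqref{cent}. The element $c'^6$ normalizes $S_1$ and is irreducible on $J$. Hence $J\subset S_1$ and $S_2\subset Z_K(J)$, which is absurd.

Suppose $p\nmid h$. Then $p\nmid|\Out(S_i)|$, so $P'\subset\prod S_i$. The centralizer of $P'$ is a maximal torus $T'$. The projections $P_i$ of $P'$ are therefore nontrivial and lie in $T'[p]$. The eigenvalues of $c'$ on $T'[p]$ are the primitive $h$-th roots of unity, each once. An orbit of $b'$ factors contributes all of $\zeta\mu_{b'}$, where $\zeta$ is an eigenvalue on $P'$. It follows that there is one orbit and $b=h/6$. So $c'^b$ makes $X^*(T')_\QQ$ a space of dimension $b$ over $\QQ(\zeta_6)$.

Let $M_j\supset S_j$ be the derived group of the centralizer of $\prod_{i\ne j}P_i$. Let $V_j$ be the span of its roots, a $\QQ(\zeta_6)$-subspace. Since $p$ is good, all roots in $\sum_{i\ne j}V_i$ are trivial on $P_j$. No root of $M_j$ is trivial on $P_j$. So no $V_j$ lies in the sum of the others, and each $V_j$ is a line. Thus $M_j\cong\SL_3$ is the derived group of a Levi subgroup.

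The $M_j$-constituents of $\fk$ are trivial, standard, dual standard or adjoint. Hence $\fk^{S_j}=\fk^{M_j}$. This subalgebra determines $M_j$, so $H'$ permutes the $M_j$. For $i\ne j$, the group $S_i$ normalizes $M_j$ and centralizes $S_j$, so it centralizes $M_j$. Therefore $M_i$ and $M_j$ commute, and $\prod M_j$ contradicts the minimality of $M$.

\noindent{\bf Step III. The socle $S$.}
All irreducible characters of $\Out(S)$ have degree at most $2$. By (R1), $P'\subset S$ and $H'=S\langle c'\rangle$. We now compare Table \ref{t:I} with the lists above.

For $K=A_1$ or ${}^2A_2$, the group $S$ is $L_2(4)$, $L_2(7)$ or $L_2(9)$. The order of $P'$ forces $p=2,7,3$ respectively.

For $K=\tD$, the group $S$ has a projective representation of degree $8$, and $3$ divides $|\Out(S)|$. The order of $P'$ leaves $S=\Omega_8^+(2)$ with $p=2$ or $5$.

For the other $K$ and $p\nmid h$, the order $|P'|$ divides $|S|$ only in these cases:
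\[
\begin{array}{c|c|l}
h&p&S\\\hline
12&5&L_2(25),\ \tF(2)'\\
12&7&\tD(2)\\
12&13&L_2(13),\ \tD(2),\ \tF(2)';\quad L_2(25),\ L_2(27),\ L_3(3)\\
18&19&L_2(19),\ U_3(8);\quad L_2(37)\\
30&31&L_2(31);\quad L_2(32),\ L_2(61),\ L_3(5)\\
18,\,30&37,\,61&L_2(37),\ L_2(61)
\end{array}
\]
The groups after a semicolon are excluded, because $\Aut(S)$ induces on a Sylow $p$-subgroup a group of order less than $h$.

For the other $K$ and $p\mid h$, consider first the odd primes and $(E_8,2)$. No listed group has order divisible by $|P'|$ when $(\dG,p)=(E_7,3)$ or $(E_8,3)$. When $I=3^3{:}13$, $2^5{:}31$ or $5^3{:}31$, the listed subgroups of $K$ of order divisible by $13$, resp.\ $31$, have $p$-rank at most $2$. The only exceptions are $L_2(27)$ for $p=3$ and $L_2(32)$ for $p=2$.

There remains $p=2$ and $e'=21$. Here $2^9\cdot7$ divides $|S|$, so $S$ is $\tD(2)$, $U_3(8)$, $\mathrm{Sp}_6(2)$ or $\Omega_8^+(2)$. The third has no automorphism of order $21$. For the fourth, $c'$ would induce triality, and by the Borel--Tits theorem it would normalize a proper parabolic subgroup. But those stable under triality have order prime to $7$. This also disposes of $p=2$ for $K=\tD$.

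Finally, the characters of $\tD(2)$ of degree at most $133$ have degrees $1,26,52$. So this group has fixed vectors in $\mathfrak e_7$, and its fixed space in the $27$-dimensional representation of $E_6$ is a line. It therefore occurs only with $K=F_4$.

\noindent{\bf Step IV. The group $H$ and the class $s$.}
The element $\gamma=s$ is regular, so its order is at least $h$. This order is prime to $p$, and it is $n$ times the order of $\gamma'$. Moreover $\gamma'$ generates $H'/S$.

Let $S=L_2(q)$. Then $e'$ exceeds the order of every non-linear element of $\Gamma\mathrm L_1(q)$. So $H'$ is $\PGL_2(q)$ if $e'=q-1$, and $L_2(q)$ if $e'=(q-1)/2$. The order of $\gamma'$ does not divide $e'$, by Lemma \ref{l:zero}(1). It thus divides $m=e'(q+1)/(q-1)$, and it equals $m$ because $m<2h/n$. We are in one of the rows already treated.

Let $p=2$ and $S=\tD(2)$ or $U_3(8)$. Then $\gamma$ has order $h+1$ or $21$. If the order is $21$, then $\gamma$ is conjugate to a generator of $\langle c\rangle$, and $H=I$. So the order is $h+1$, and $H=S$.

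In the remaining cases $\gamma$ has order greater than $h$, by Lemma \ref{l:zero}(1). The normalizer of $P'$ in $\Aut(S)$ determines $H'=S\langle c'\rangle$. We list the orders greater than $h$ in the generating cosets:
\[
\begin{array}{c|ccccc}
p&5&7,\,13&5&13&19\\\hline
H'&\Omega_8^+(2).3&\tD(2).3&\tF(2)'&\tF(2)&U_3(8).6\\
\text{orders}&18,21,24&18,21,24&13,16&16,20&24
\end{array}
\]
In the first column $H$ is the full preimage of $H'$, since $\Omega_8^+(2)$ has no linear representation of degree $8$. Order $21$ is impossible for $p=7$. Order $13$ gives $L_2(25)$, by Lemma \ref{l:zero}. In \S\ref{a:24} we use \eqref{stick} to exclude $24^+$ for $p=5,13$, and $24^-$ for $p=7$.
\end{proof}

\section{Construction of the remaining covers}\label{s:cov}

It remains to prove sufficiency in the rows of Table \ref{t:F} which involve neither $\PGL_2$ nor $L_2$. The following embeddings are known: $\tD(2).3$ and $2^2.\Omega_8^+(2).3$ in $F_4$, and $\tF(2)$ in $E_6$ \cite{CW,CST}; and $U_3(8).6$ in $E_7$ \cite{GRy}.

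For each entry it suffices to find a homomorphism $\pi\to\Gamma$ which is tame at $0$ with $\gamma$ of the stated order, and wild at $\infty$ with breaks at most $1/h$. Its composite with any embedding is admissible, and has monodromy $\Gamma$ by Proposition \ref{p:nec}. The elements of $\Gamma$ specified by the entry generate a single class of cyclic subgroups, and $\dG$ has a single regular class of order $h+1$. So Proposition \ref{p:rig} finishes the proof of Theorem \ref{th:fin}.

\subsection{Characteristic $2$}
For $U_3(8)$, use its action on the Hermitian curve, as in \cite{Gr}. The quotient is $\PP^1$, with one tame branch point of index $19$ and one wild branch point. At the latter the inertia group is $2^{3+6}{:}21$, with lower breaks $1$ and $9$. The largest upper break is $\frac1{21}(1+\frac8{64})=\frac3{56}<\frac1{18}$. The cover for $\tD(2)$ is constructed in \S\ref{a:D4}.

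\subsection{The group $U_3(8).6$}
Let $p=19$. Let $V$ be the reduction modulo $2$ of the classical Kloosterman sheaf of rank $3$ with trivial characters. It is irreducible, being totally wild with Swan conductor $1$. Squaring $\psi$ amounts to translating by $8$. So the Frobenius twist of $V$ satisfies $V^{(2)}\cong[8]^*V$.

Since $8^3=-1$ in $\FF_{19}$, we get $V^{(8)}\cong V^\vee$, and the monodromy lies in $\mathrm{SU}_3(8)$. The isomorphism $V^{(2)}\cong[8]^*V$ is unique up to a scalar. It therefore descends the projectivization of $V$, along $t\mapsto t^6$, to a homomorphism $\pi\to U_3(8).6$. Its breaks are at most $1/18$. By \eqref{GOS}, $\gamma^6$ has a single Jordan block, so $\gamma$ has order $24$.

\subsection{The sheaves of type $F_4$ modulo $2$}\label{ss:mod2}
Let $\dG=F_4$, split over $\ZZ$. Let $p\in\{5,7,13\}$ and $\ell=2$. Fix an admissible parameter $\rho_\infty$ with $P\subset\dT$ and $c\in N(\dT)(\ZZ)$. A bar denotes reduction modulo $2$.

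An admissible $\rho$ which restricts to $\rho_\infty$ has integral values. Indeed its image fixes a point of the building. The points fixed by $P$ form the apartment of $\dT$, and in this apartment $c$ fixes only the origin.

\begin{lemma}\label{l:mod2}
A homomorphism $\bar\rho:\pi\to\dG(\overline\FF_2)$ which is tame at $0$ and equals $\bar\rho_\infty$ on $\cI_\infty$ is determined by the class of the semisimple part of $\bar\gamma$.
\end{lemma}
\begin{proof}
Let $W$ be the adjoint representation modulo $2$. Then $W^P$ is the Lie algebra of $\dT$, on which $1-c$ has determinant $1$. So $H^*(\cI_\infty,W)=0$, and $W$ has no invariants or coinvariants under $\pi$. Since $H^2(\pi,W)=0$, the deformation space of $\bar\rho$ over the Witt vectors is smooth, of relative dimension $\Sw(W)=4$.

The map $H^1(\pi,W)\to H^1(\cI_0,W)=W/(\bar\gamma-1)W$ is onto, because $H^2_c(\Gm,W)=0$. Hence $\bar\gamma$ is regular and this map is bijective. The adjoint quotient $\dG\to\mathbb A^4$ is smooth at regular elements \cite[Theorem 1.5]{St}. Therefore the image of $\gamma$ in $\mathbb A^4$ identifies the deformation space with the formal neighbourhood of a point.

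So there is a unique deformation whose $s$ has odd order. By uniqueness it is fixed by a power of Frobenius, and so it is admissible. We may take it equal to $\rho_\infty$ on $\cI_\infty$.

By Proposition \ref{p:rig}, two lifts obtained in this way with the same $s$ are conjugate up to a translation by some $a$. Multiplication by $a^{1/12}$ on $P$ is then induced by an element of the Weyl group commuting with $c$. This element is a power of $c$, so $a=1$. The centralizer of $I$ is $\dT^c=1$, so the two lifts are equal.
\end{proof}

Let $F$ be a Steinberg endomorphism of $\dG_{\overline\FF_2}$ which fixes $\bar I$ pointwise. Let $g\in\dG^F$ have order prime to $2p$. Lift $g$ to an element $s$ of the same order, and take the admissible $\rho$ with data $(\rho_\infty,s)$. The lemma gives $F\bar\rho=\bar\rho$. We obtain a homomorphism $\bar\rho:\pi\to\dG^F$ with breaks at most $1/12$, for which the odd part of $\bar\gamma$ is conjugate to $g$ in $\dG$.

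To find $F$, identify $X_*(\dT)$ with $\ZZ[\zeta]$, $\zeta=\zeta_{12}$, so that $c$ acts as $\zeta$. The short coroots are the elements
\begin{equation}\label{roots}
\zeta^j,\quad(1+\zeta)\zeta^j\qquad(j\in\ZZ/12),
\end{equation}
and the long ones are their multiples by $1+\zeta^3$. The group $P$ is the kernel of a prime $\mathfrak p$ above $p$.

\noindent{\bf Case I: the Ree group.} For $p=5,13$ we have $1+\zeta^3\equiv\zeta^j\bmod\mathfrak p$ for some $j$. The endomorphism $(1+\zeta^3)\zeta^{-j}$ exchanges the two lengths and commutes with $c$. It is thus induced by some $F$ with $\dG^F=\tF(2)$, and $F$ fixes $\bar P$ pointwise. After composing with conjugation by an element of $\dT$, it also fixes $\bar c$.

Take $g=1$, or $g$ of order $5$ when $p=13$. Composing with $\tF(2)\subset E_6$ shows that $\bar\gamma$ has order at least $12$. So its order is $16$, resp.\ $20$.

\noindent{\bf Case II: the groups of type $D_4$.} For $p=5,7,13$ we have $2\equiv\zeta^j\bmod\mathfrak p$, where $\zeta^j$ has order $4,3,12$. Let $F$ be the standard Frobenius followed by $\Ad(\bar c^{-j})$. It fixes $\bar I$ pointwise. Let $M\supset\dT$ be the subgroup $D_4$. Then $(M.3)^F$ is $\Omega_8^+(2).3$ for $p=5$, and $\tD(2).3$ for $p=7,13$.

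Choose $g$ in an outer coset of this group: of order $9$, or of order $21$ if $p\ne7$, or of order $3$ and centralizing $G_2(2)$. Then $s\in\Sigma(D_4)$. By Proposition \ref{p:locus}, $H$ normalizes a subgroup $D_4$ containing $P$. This subgroup contains $\dT$, so it is $M$. Hence $\bar\rho$ has values in $(M.3)^F$. For $p=5$, lift $\bar\rho$ to $2^2.\Omega_8^+(2).3$; this does not change the breaks.

By Proposition \ref{p:nec}, $\bar\gamma$ has order $18$, $21$ or $24$, unless the image is $\bar I$. In that case $g$ would be conjugate to $\bar c^{\pm4}$. But the centralizer of $\bar c^4$ has type $A_2A_2$ and does not contain $G_2(2)$. This completes the proof of Theorem \ref{th:fin}.

\section{Appendix: a cover with group $\tD(2)$ in characteristic $2$}\label{a:D4}

We pull back the Lang torsor along a line, a device familiar from Nori's work on Abhyankar's conjecture. Let $D=\mathrm{Spin}_8$ over $\overline\FF_2$, and label its roots as in \eqref{roots}. Choose a Steinberg endomorphism with $F(u_\beta(y))=u_{\zeta\beta}(y^2)$. Then $D^F=\tD(2)$, and the fixed points of $F$ in the maximal torus form a group $\mu_{13}$. Put $\alpha=1+\zeta$ and
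\[
Y=\{(g,z)\in D\times\mathbb A^1\mid g^{-1}F(g)=u_\alpha(z)\}.
\]
This is a $D^F$-torsor over $\mathbb A^1$. The group $\mu_{13}$ acts on it by right multiplication, and it acts faithfully on $z$. So $Y$ descends along $t=z^{13}$ to a homomorphism $\pi\to\tD(2)$, with $\gamma$ of order $13$. We must show that $Y$ is nontrivial, and that its breaks at $\infty$ are at most $13/12$.

Take a point $g$ of $Y$ over an algebraic closure of $\overline\FF_2((z^{-1}))$. Let $\deg$ be minus the valuation, with $\deg z=1$, extended to vectors and matrices as a maximum. Put $y_\beta=\Ad(g)e_\beta$, $n_\beta=\deg y_\beta$ and $N=\deg\Ad(g)$. The semilinear action of $F$ on the Lie algebra doubles degrees, and
\[
F(y_\beta)=\Ad(g)\Ad(u_\alpha(z))e_{\zeta\beta}.
\]
The $z^2$-term of $\Ad(u_\alpha(z))$ has its image in the line of $e_\alpha$. So $2N\le\max(N+1,n_\alpha+2)$, that is,
\begin{equation}\label{N}
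N\le\max(1,\,1+n_\alpha/2).
\end{equation}
The sum $\alpha+\zeta^j\alpha$ is not a root for $j=1,2,3$, while $\alpha+\zeta^4\alpha=\zeta^2\alpha$. Hence $n_{\zeta^j\alpha}=2^jn_\alpha$ for $0\le j\le3$, and
\begin{equation}\label{rec}
F^4(y_\alpha)=y_{\zeta^4\alpha}+z\,y_{\zeta^2\alpha}.
\end{equation}
Thus $16n_\alpha\le\max(N,1+4n_\alpha)$. Together with \eqref{N}, this gives $n_\alpha\le1/12$.

Let $\deg\delta<-1/12$ and $x=gu_\alpha(\delta)g^{-1}$. In the three representations of degree $8$ we have $x=1+\delta y_\alpha$, so $x$ reduces to $1$. The product $b=xF(x)F^2(x)\cdots$ converges, and $b^{-1}g$ is a point of $Y$ over $z+\delta$. So $Y$ splits over the disc $\deg(\delta/z)<-13/12$. By the description of the upper ramification filtration in \cite{AS}, its breaks are at most $13/12$.

Suppose that $Y$ is trivial. Then we can take $g$ polynomial in $z$, so that all degrees are nonnegative integers. We get $n_\alpha=0$ and $N\le1$. The root $\beta=(1+\zeta^5)\alpha$ satisfies $\zeta\beta+\alpha=\zeta\alpha$. So $2n_\beta\le\max(N,1+n_{\zeta\alpha})=1$, and $n_\beta=0$. Next $2n_{\zeta^4\alpha}\le\max(N,1+n_\beta)=1$, and $n_{\zeta^4\alpha}=0$. The two sides of \eqref{rec} now have degrees $0$ and $1$, a contradiction.

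\section{Appendix: the classes of order $24$}\label{a:24}

By Step III of Proposition \ref{p:nec}, the groups concerned lie in $F_4$. By Proposition \ref{p:rig}, we may therefore apply \eqref{stick} with $\dG=F_4$. Take the roots $\pm e_i\pm e_j$, $\pm e_i$, $\frac12(\pm e_1\pm\dots\pm e_4)$, and write $s=\exp(2\pi ix/24)$. Put $\beta(a)=24B_p(a/24)$. This is the mean of $(a\bmod24)-12$ and $(pa\bmod24)-12$. Pairing \eqref{stick} with $e_1$ gives
\begin{equation}\label{test}
2\beta(x_1)+\sum_{i\ge2,\ \pm}\beta(x_1\pm x_i)+\sum_{\pm,\pm,\pm}\beta\Bigl(\frac{x_1\pm x_2\pm x_3\pm x_4}2\Bigr)=0 .
\end{equation}

In $2^2.\Omega_8^+(2).3$, the $3$-part of $s$ is $\sigma$, with coordinates $(0,0,0,16)$, and the $2$-part lies in $G_2(2)\subset G_2$. In type $24^+$, its eigenvalues in degree $7$ are $1,-1,-1$ and the primitive $8$-th roots of unity. So $x=(3,9,-12,16)$.

In $\tD(2).3$, the $3$-part has trace $8$ in degree $26$. Its centralizer in $F_4$ is thus $\mathrm{GSp}_6$, in which it is a scalar. The eigenvalues of the $2$-part in degree $6$ are the primitive $8$-th roots of unity, together with $\pm i$ in type $24^+$ and $\pm1$ in type $24^-$. So $s$ has the eigenvalues $\zeta_{24}^{\,y\pm v_i}$, with $v=(3,6,9)$ and $y=8$, resp.\ $y=2$. Here $x=(v_1+v_2,\,v_1-v_2,\,v_3+y,\,v_3-y)$.

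The three terms of \eqref{test} are as follows.
\[
\begin{array}{r|c|c|c}
p&\text{type}&x&\text{left side of \eqref{test}}\\\hline
5&24^+&(3,9,-12,16)&-6+6+12=12\\
7&24^-&(9,-3,11,7)&0+12-24=-12\\
13&24^+&(9,-3,17,1)&6-18+24=12
\end{array}
\]
None of the sums vanishes, so these three classes do not give finite monodromy.

\end{document}
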